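# Spectral cluster and uniform resolvent estimates on compact manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform Sobolev inequality for the Dirichlet and Neumann Laplacians on every smooth compact Riemannian manifold with boundary, in every dimension $n\ge3$. It was known for $n=3,4$. The proof has two parts. First, spectral cluster bounds imply $L^p\to L^q$ resolvent bounds without loss, also when there is a boundary and the exponents are not dual. Second, Sogge's cluster bounds remain true in the presence of a boundary for $q>2(n^2+n+2)/(n^2-n)$. This range contains the Sobolev exponent, and it is larger than that of Smith and Sogge for every $n\ge3$.

## 1. Introduction

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge3$, and let $\lambda\ge1$. For $\partial M=\emptyset$, Dos Santos Ferreira, Kenig and Salo [DKS] established the uniform Sobolev inequality
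$$\|u\|_{L^{\frac{2n}{n-2}}}\lesssim\|(\Delta_g+(\lambda+i)^2)u\|_{L^{\frac{2n}{n+2}}},\tag{1.1}$$
whose Euclidean model is due to Kenig, Ruiz and Sogge [KRS]. It was refined in [BSSY] and extended to the critical exponent $q_n=2(n+1)/(n-1)$ in [FS, BDK]. Resolvent estimates of this kind imply Sogge's bounds [So] for $\Pi_\lambda=\mathbf 1_{[\lambda,\lambda+1]}(\sqrt{-\Delta_g})$, namely
$$\|\Pi_\lambda\|_{L^2\to L^q}\lesssim\lambda^{\sigma(q)},\qquad\sigma(q)=n\big(\tfrac12-\tfrac1q\big)-\tfrac12,\qquad q\ge q_n.\tag{1.2}$$
Cuenin [C] proved the converse implication for dual exponents on closed manifolds with Lipschitz metric.

A boundary raises two problems, both left open in [C]. The first is that the argument there does not treat glancing points, so a cluster bound for one boundary condition gives a resolvent bound only up to a logarithm.

The second is that (1.2) fails for $q$ near $q_n$, because of whispering gallery modes [G]. Smith and Sogge [SS2] proved (1.2) for $q\ge5$ if $n=3$ and for $q\ge4$ if $n\ge4$. They conjectured it for $q\ge(6n+4)/(3n-4)$. Their range contains $2^*=2n/(n-2)$ only if $n\le4$, and [C] obtains (1.1) only in those dimensions.

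We solve the first problem, and enough of the second to prove (1.1) for all $n\ge3$. A ray at angle $\theta$ to the boundary may be reflected $1/\theta$ times. The method of [SS2] adds up estimates on intervals of length $\theta$, at a cost $\theta^{-1/q}$. We show that the reflections leave the dispersion in $n-2$ tangential directions intact, provided the curvature of the boundary along the ray does not vanish. Points where it vanishes are removed by decoupling and induction on scales.

Several ingredients are borrowed.

- The factorization and the use of the Christ–Kiselev lemma follow [KT, C].
- The dyadic decomposition in $\theta$ and the small-angle gain come from [SS2].
- Our approximate invariants are a finite-order version of Melrose's normal form [M]. We use them as commuting vector fields, in the manner of Klainerman.
- Sorting glancing points by order of contact goes back to [MS].
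- Freezing coefficients in order to apply decoupling is as in [BHS, ILX].

For strictly convex boundaries, sharp dispersive estimates for the wave equation are proved in [ILLP, IS]. We do not use them, and we assume no convexity.

## 2. Main results

If $\partial M\ne\emptyset$, then $\Delta_g$ carries either the Dirichlet or the Neumann condition.

### 2.1. From spectral cluster to resolvent bounds

**Theorem 2.1.** *Let $(M,g)$ be compact, of dimension $n\ge2$, with Lipschitz metric. If $\partial M\neq\emptyset$, assume that $g=dz^2+g_z$ in a collar, as is always the case for smooth $g$. Let $1<p\le2\le q<\infty$ and $0<\frac1p-\frac1q\le\frac2n$. Suppose that*
$$\|\Pi_\lambda\|_{L^2\to L^s}\lesssim\lambda^{\gamma(s)}\qquad(\lambda\ge1,\ s=p',q),$$
*where $\gamma(s)\ge\max(0,\sigma(s))$. Then*
$$\|(\Delta_g+(\lambda+i)^2)^{-1}\|_{L^p\to L^q}\lesssim\lambda^{\gamma(p')+\gamma(q)-1}.$$

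**Remark 2.2.** The case $\partial M=\emptyset$, $p=q'$ is [C, Theorem 2.1]. For the Dirichlet problem with strictly concave boundary, (1.2) holds for all $q\ge q_n$ by [SS1]. Theorem 2.1 therefore removes the logarithm from the resolvent bound in [C] for that case.

### 2.2. Manifolds with smooth boundary

Put
$$q_0=\frac{2(n^2+n+2)}{n(n-1)}=2^*-\frac{8}{n(n-1)(n-2)}.$$

**Theorem 2.3.** *Let $(M,g)$ be smooth and compact, with boundary, of dimension $n\ge3$. Then $\|\Pi_\lambda\|_{L^2\to L^q}\lesssim\lambda^{\sigma(q)}$ for $q_0<q\le\infty$.*

**Theorem 2.4.** *In the same setting, let $q_0<p',q<\infty$ and $\frac1p-\frac1q\le\frac2n$. Then*
$$\|(\Delta_g+(\lambda+i)^2)^{-1}\|_{L^p\to L^q}\lesssim\lambda^{n(\frac1p-\frac1q)-2}.$$
*In particular, (1.1) holds for all $u$ in the domain of $\Delta_g$, in every dimension $n\ge3$.*

**Remark 2.5.** The exponent $\sigma(q)$ is optimal on every manifold. The range of $q$ is probably not. We do not prove the full conjecture of Smith and Sogge: the interval $\frac{6n+4}{3n-4}\le q\le q_0$ remains open.

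### 2.3. Overview of results

| | Earlier | Here |
|---|---|---|
| Cluster $\Rightarrow$ resolvent | $\partial M=\emptyset$, $p=q'$ [C] | boundary allowed, $p\le2\le q$ |
| (1.2) with boundary, $n=3$ | $q\ge5$ [SS2] | $q>14/3$ |
| (1.2) with boundary, $n\ge4$ | $q\ge4$ [SS2] | $q>q_0$ |
| (1.1) with boundary | $n=3,4$ [C] | all $n\ge3$ |

### 2.4. Outline of the paper

Section 3 proves Theorem 2.1. Section 4 sets up a class of local problems that is closed under rescaling. Sections 5 and 6 treat nondegenerate and degenerate glancing points. Section 7 deduces Theorems 2.3 and 2.4.

### 2.5. Notation and quoted results

We write $D=-i\partial$ and $\|\cdot\|$ for the $L^2$ norm. $\mathrm{Op}$ is the left semiclassical quantization, $H^k_h$ are the semiclassical Sobolev spaces, and $H_f$ is the Hamilton field of $f$. The function $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. We use the standard calculus [Z], drop errors of size $O(h^\infty)$, and quote three results.

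**(CK)** [CK]. If $f\mapsto\int K(t,t')f(t')\,dt'$ is bounded from $L^p(\mathbb R;X)$ to $L^q(\mathbb R;Y)$ and $p<q$, then so is its truncation to $t'<t$, with comparable norm.

**(KTZ)** [KTZ]. Let $\mathsf p$ be a real symbol on $T^*\mathbb R^n$ and $b\in C_c^\infty$. Suppose that, at the zeros of $\mathsf p$ in $\operatorname{supp}b$, we have $\partial_\xi\mathsf p\ne0$ and $\{\xi:\mathsf p(x,\xi)=0\}$ has definite second fundamental form. Then
$$\|\mathrm{Op}(b)w\|_{L^s}\lesssim h^{-\sigma(s)}\big(\|w\|+h^{-1}\|\mathrm{Op}(\mathsf p)w\|\big),\qquad s\ge q_n.$$

**(BD)** [BD]. Let $\psi$ have definite Hessian on a ball in $\mathbb R^{n-2}$. Let $f_j$ be functions on $\mathbb R^{n-1}$ with Fourier supports in boundedly overlapping sets $\{|\eta-\eta_j|\lesssim\theta,\ |\tau-\psi(\eta)|\lesssim\theta^2\}$. Then
$$\Big\|\sum f_j\Big\|_{L^s}\lesssim_\epsilon\theta^{-\epsilon}\Big(\sum\|f_j\|_{L^s}^2\Big)^{1/2},\qquad2\le s\le2^*.$$

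The last two hold uniformly over bounded, uniformly nondegenerate families.

## 3. From spectral cluster to resolvent bounds

### 3.1. Reductions

The double of $M$ has a Lipschitz metric and an isometric involution $\iota$. The Dirichlet (Neumann) Laplacian is the restriction of its Laplacian to odd (even) functions, which we call *symmetric*. If $\partial M=\emptyset$, every function counts as symmetric.

Put $h=1/\lambda$, $P=-h^2\Delta_g-1$, $G=(P-2ih+h^2)^{-1}$ and $E=(P+2)^{-1}$. We must show that $\|Gf\|_{L^q}\lesssim h^{-1-\gamma(p')-\gamma(q)}\|f\|_{L^p}$ for symmetric $f$.

Gaussian heat kernel bounds and the Hardy–Littlewood–Sobolev inequality give
$$\|E\|_{L^s\to L^{s_1}}\lesssim h^{-n(1/s-1/s_1)},\qquad1<s\le s_1<\infty,\quad\tfrac1s-\tfrac1{s_1}\le\tfrac2n.\tag{3.1}$$
Apply the hypothesis and Cauchy–Schwarz to the clusters below $2\lambda$, and (3.1) to the rest. For symmetric $u$ this gives
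$$\|u\|_{L^s}\lesssim h^{-\gamma(s)}\big(\|u\|+h^{-1}\|Pu\|\big),\qquad s=p',q.\tag{3.2}$$

Since $G=E+(2+2ih-h^2)GE$ and $E$ obeys the desired bound, we may replace $f$ by $Ef$. With $\Lambda=h^{-1-\gamma(p')}$, we may thus assume $\|f\|_{L^p}\le1$ and $\|f\|\lesssim h^{1/2}\Lambda$.

Let $u=Gf$. The dual of (3.2) and elliptic regularity give $\|u\|_{H^2_h}\lesssim\Lambda$ and $\|Pu\|\lesssim h^{1/2}\Lambda$. Our goal is $\|u\|_{L^q}\lesssim h^{-\gamma(q)}\Lambda$. By Sobolev embedding, terms of size $h^{1/2}\Lambda$ in $H^2_h$ are acceptable. In particular, we may assume that $h$ is small.

### 3.2. Factorization

Localize with a cutoff $\psi$ to a small chart in which $g$ is close to the Euclidean metric. At the boundary, take $\iota(x',z)=(x',-z)$ and $\psi$ even. In an interior chart, (3.2) holds without a symmetry condition.

The part of $\psi u$ with semiclassical frequencies away from the unit sphere is $O(\|Pu\|+h\Lambda)$ in $H^2_h$, by ellipticity. It remains to bound $v=b(hD)\psi u$, with $b$ supported near a unit covector $\xi_0$. Write $x=(t,\bar x)$ and $\xi=(\tau,\bar\xi)$, choosing $t$ as follows.

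- (a) In an interior chart, $t$ is any coordinate for which $\tau(\xi_0)>0$.
- (b) In a boundary chart with $\xi_0$ not conormal, $t$ is a tangential coordinate with $\tau(\xi_0)>0$. We take $b$ invariant under $\iota$, supported near $\xi_0$ and its reflection.
- (c) In a boundary chart with $\xi_0$ conormal, $t=\pm z$ and $\tau(\xi_0)=1$.

Near $\operatorname{supp}b$, the symbol of $P$ factors as $e(x,\xi)(\tau+k(x,\bar\xi))$, with $e\neq0$ and $k$ real. Extend $k$ globally so that it stays close to $-\tau(\xi_0)$ and equals this constant for large $\bar\xi$. In case (b), keep it invariant under $\iota$.

These symbols are Lipschitz in $x$ and smooth in $\xi$. For such symbols with compact frequency support, the kernels are $O(h^{-n}\langle(x-y)/h\rangle^{-\infty})$. Hence the operators are bounded on every $L^s$, and the product and adjoint rules hold modulo $O_{L^2\to L^2}(h)$.

Let $H(t)$ be the self-adjoint part of $k(t,\bar x,hD_{\bar x})$, and let $U(t,t')$ be the unitary propagator of $hD_t+H(t)$. Let $B=\psi_1(x)b_1(hD_{\bar x})$ be a slightly larger cutoff, invariant under $\iota$ in case (b). It acts at fixed $t$. We have $v=Bv$ and
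$$(hD_t+H)v=B^*f_1+f_2,\qquad f_1=\mathrm{Op}(b/e)\psi f,\quad\|f_1\|_{L^p}\lesssim1,\quad\|f_2\|\lesssim h\Lambda.\tag{3.3}$$

### 3.3. From homogeneous to inhomogeneous estimates

We claim that $w=BU(t,t')w_0$ satisfies
$$\|w\|_{L^s}\lesssim h^{-\gamma(s)}\|w_0\|,\qquad s=p',q,\tag{3.4}$$
where $w_0$ is assumed symmetric in case (b).

Since $H$ is Lipschitz in $t$, we have $(hD_t)^jU=(-H)^jU+O(h)$ for $j\le2$. The symbol of $P$ vanishes at $\tau=-k$, so $\|Pw\|\lesssim h\|w_0\|$. In case (a), (3.2) now applies. It also applies in case (b), because $U$ and $B$ commute with $\iota$.

In case (c), apply (3.2) to the symmetric function $w\pm\iota w$. Here $(hD_t+H)w=O(h)$ and $H+1$ has small norm. Therefore
$$w=\chi(hD_t-1)(w\pm\iota w)+O(h\|w_0\|)$$
in $H^1_h$. The error is frequency localized in $\bar x$, so Bernstein's inequality bounds its $L^s$ norm by $h^{1/2-\sigma(s)}\|w_0\|$. This proves (3.4).

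By (3.4) and its dual, the operator with kernel $B(t)U(t,t')B(t')^*$ maps $L^p$ to $L^q$ with norm $O(h^{-\gamma(p')-\gamma(q)})$. In case (b), we insert the projection onto symmetric functions. By (CK), the truncation to $t'<t$ has the same bound.

Now solve (3.3) by Duhamel's formula, starting at a time before the support of $\psi_1$. The term $f_1$ contributes $O(h^{-1-\gamma(p')-\gamma(q)})$. By (3.4) and Minkowski's inequality, $f_2$ contributes $O(h^{-\gamma(q)}\Lambda)$. Theorem 2.1 follows. ∎

## 4. A class of local problems

From now on $g$ is smooth and $d=n-2\ge1$. Fix $q\in(q_0,2^*]$ and put
$$\kappa(s)=(n+1)\big(\tfrac12-\tfrac1s\big)-1,\qquad\vartheta=1-q_n/q.$$
Then $\kappa(q_n)=0<\kappa(q)$. Fix an integer $N_0\ge1/\kappa(q)$. Fix also $0<\beta<1/4$ such that
$$\vartheta-\frac2q+\frac{d\vartheta}{2\beta}>0,\qquad\Big(\beta+\frac n2\Big)\Big(1-\frac2q\Big)>1.\tag{4.1}$$
This is possible with $\beta$ slightly less than $1/(n+1)$. Indeed, both inequalities become equalities at $q=q_0$, $\beta=1/(n+1)$, and both left sides increase with $q$.

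### 4.1. Boxes and rescaling

Use boundary normal coordinates $x'=(t,y)\in\mathbb R\times\mathbb R^d$ and $z\ge0$. The dual variables are $\xi'=(\tau,\eta)$ and $\zeta$, and we write $X=(x',\xi')$. From here on, $\mathrm{Op}$ acts in $x'$, with $z$ as a parameter.

The symbol of $-h^2\Delta_g-1$ is $\mathsf p=\zeta^2+r(z,X)$, where $r$ is quadratic in $\xi'$ and is extended smoothly to $z<0$. Put $r_0=r|_{z=0}$. The *glancing set* is $\{z=r_0=0\}$. On a small neighborhood $\mathcal O$ of a glancing point we may assume
$$\partial_\tau r\ge c_0,\qquad\langle\partial^2_{\xi'}r\,v,v\rangle\ge c_0|v_\eta|^2\quad\text{for all }v=(v_\tau,v_\eta).\tag{4.2}$$
Put
$$V=H_{r_0}/\partial_\tau r_0,\qquad a=\partial_zr|_{z=0},\qquad a_j=V^ja.$$
A *glancing curve* is an integral curve $\Gamma(t)=(t,y(t),\tau(t),\eta(t))$ of $V$ in $\{r_0=0\}$.

A *box* $B$ consists of a glancing curve $\Gamma$, a time $t_0$, a length $\ell\le1$ and an angle $\theta\le1$. With $t=t_0+\ell\tilde t$, define
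$$\Phi_B(\tilde X)=\big(t,\ y(t)+\ell\theta\tilde y,\ \tau(t)+\theta^2\tilde\tau-\theta\dot y\cdot\tilde\eta+\ell\theta\dot\eta\cdot\tilde y,\ \eta(t)+\theta\tilde\eta\big),$$
$$r_B(\tilde z,\tilde X)=\theta^{-2}r(\ell\theta\tilde z,\Phi_B\tilde X),\qquad\tilde h=h/(\ell\theta^2).$$
The map $\Phi_B$ is induced by the substitution
$$u=e^{i(\varsigma(t)+\eta(t)\cdot(y-y(t)))/h}\,\tilde u\Big(\frac{t-t_0}\ell,\frac{y-y(t)}{\ell\theta},\frac z{\ell\theta}\Big),\qquad\dot\varsigma=\tau+\eta\cdot\dot y,\tag{4.3}$$
which preserves both boundary conditions.

Let $\Omega_k=\{|z|,|X|<k\}$. We call $B$ *admissible* if $\Omega_{10}$ is mapped into the domain of $r$ and
$$\ell^{j+1}|a_j(\Gamma(t_0))|\le\theta\quad(0\le j<N_0),\qquad\ell^{N_0+1}\le\theta.\tag{4.4}$$
Let $\mathcal R$ be the set of all $r_B$ with $B$ admissible for the original symbol on $\mathcal O$.

**Lemma 4.1.** *The family $\mathcal R$ is bounded in $C^\infty(\Omega_{10})$, and its members satisfy (4.2). If $r\in\mathcal R$ and $B$ is admissible for $r$, then $r_B\in\mathcal R$.*

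*Proof.* Expand $r$ about $(0,\Gamma(t))$. The terms linear in $\tilde y,\tilde\eta$ cancel by Hamilton's equations. Hence $r_B-\ell\theta^{-1}a(\Gamma(t))\tilde z$ is bounded in $C^\infty$. So is $\ell\theta^{-1}a(\Gamma(t_0+\ell\tilde t))$, by (4.4) and Taylor's formula.

Condition (4.2) is invariant under the rescaling. A composition of two rescalings is the rescaling about the image curve, with the products of the lengths and of the angles. The conditions (4.4) multiply. ∎

There is $c_1>0$ such that, for all $r\in\mathcal R$, every box centered in $|X|\le8$ with $\theta$ small and $\ell=c_1\theta$ is admissible.

### 4.2. The main estimate

Fix $\chi_*\in C_c^\infty(\Omega_{10})$ equal to $1$ on $\Omega_9$. For $r\in\mathcal R$, let $R$ be the self-adjoint part of $\mathrm{Op}(\chi_*r)$. Consider the self-adjoint operator
$$P=(hD_z)^2+R\quad\text{on }L^2(\mathbb R^n_+),\qquad\|u\|_P=\|u\|+h^{-1}\|Pu\|,$$
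with the given boundary condition.

Fix $\chi_0(X)$ supported in $|X|<5$ and equal to $1$ for $|X|\le4$. Let $\mathbf C(h_0)$ be the least constant, not less than $1$, such that
$$\|\mathrm{Op}(\chi_0)u\|_{L^q(z<1)}\le\mathbf C(h_0)\,h^{-\sigma(q)}\|u\|_P\qquad\text{for all }r\in\mathcal R,\ h_0\le h\le1.$$

**Proposition 4.2.** *The constant $\mathbf C(h)$ is bounded as $h\to0$.*

The proof ends in Section 6. We record three elementary facts.

- Since $R$ is bounded, $\|(hD_z)^ju\|\lesssim\|u\|_P$ for $j\le2$.
- A *product cutoff* $\psi(z)\mathrm{Op}(b(X))$, with $\psi$ constant near $0$, preserves the domain of $P$ and is bounded for $\|\cdot\|_P$. Only the norms of $u$ and $Pu$ over a neighborhood of $\operatorname{supp}\psi$ enter this bound.
- For compactly supported $b$, Bernstein's inequality gives
$$\|\mathrm{Op}(b)w\|_{L^s}\lesssim h^{-\sigma(s)-1/2}(\|w\|+\|hD_zw\|).\tag{4.5}$$

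In particular, $\mathbf C(h)$ is finite.

**Lemma 4.3.** *Let $b$ be bounded in $C_c^\infty(\Omega_8)$ and supported at a fixed positive distance from the glancing set. Then $\|\mathrm{Op}(b)u\|_{L^s}\lesssim h^{-\sigma(s)}\|u\|_P$ for $s\ge q_n$.*

*Proof.* By a partition of unity, we may replace $u$ by its image $v$ under a product cutoff on whose support $z\ge c$, or $r\ge c$, or $r\le-c$. By (4.2), the fibers of $\{\mathsf p=0\}$ have definite second fundamental form.

If $z\ge c$, apply (KTZ) on $\mathbb R^n$. The part with large $|\zeta|$ is elliptic and is covered by (4.5).

If $r\ge c$, pairing $Pv$ with $v$ gives $\|v\|+\|hD_zv\|\lesssim h\|u\|_P$. Then use (4.5).

If $r\le-c$, let $L$ be self-adjoint, with positive symbol equal to $\sqrt{-r}$ near the support. Then $v_\pm=(hD_z\pm L)v$ satisfy $(hD_z\mp L)v_\pm=O(h)$ in $z>0$. Continue them to $z<0$ by solving the homogeneous equations, and cut off. Now (KTZ) applies to $v_\pm$, and $2Lv=v_+-v_-$. ∎

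**Lemma 4.4.** *Let $v$ be the image of $u$ under a product cutoff supported in $\Omega_9$. For $Ch\le\Delta\le1$ and any $t_0$,*
$$\|\langle(t-t_0)/\Delta\rangle^{-1}v\|\lesssim\Delta^{1/2}\|u\|_P.$$

*Proof.* Let $f(t)=\Delta^{-1/2}\langle(t-t_0)/\Delta\rangle^{-1}$, and let $G$ be a bounded primitive of $f^2$. Then $|\langle h^{-1}[R,G]v,v\rangle|\lesssim\|u\|_P^2$.

The operator-valued kernel of $R$ in $(t,t')$ is $O(h^{-1}\langle(t-t')/h\rangle^{-\infty})$. Also, with $s=|t-t'|/\Delta$,
$$G(t')-G(t)=(t'-t)f(t)f(t')\big(1+O(s\langle s\rangle^2)\big).$$
Schur's test gives $\frac ih[R,G]=f\big(\mathrm{Op}(\partial_\tau(\chi_*r))+O(h/\Delta)\big)f$. Likewise, $f$ commutes with microlocal cutoffs up to $O(h/\Delta)f$.

By (4.2) and Gårding's inequality, $\|fv\|^2\lesssim\|u\|_P^2+(h/\Delta)\|fv\|^2$. The last term can be absorbed. ∎

### 4.3. Decoupling into boxes

Let $r\in\mathcal R$, $\theta\ge h^\beta$ and $\ell\ge c_1\theta$, with $\ell$ small. Let $c>0$ be a small fixed constant and put $t_i=ic\ell$. Denote by $(y_i,\eta_i)(X)$ the values of $(y,\eta)$ where the $V$-orbit of $X$ meets $t=t_i$.

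With $\varphi$ a smooth partition of unity adapted to the integer lattice, put
$$\varphi_B=\varphi\Big(\frac t{c\ell}-i\Big)\,\varphi\Big(\frac{y_i}{c\ell\theta}-k\Big)\,\varphi\Big(\frac{\eta_i}{c\theta}-k'\Big).$$
Here $B$ is the box at time $t_i$ about the glancing curve $y_i=c\ell\theta k$, $\eta_i=c\theta k'$.

On $\{|X|\le7,\ |r_0|\le c\theta^2\}$ we have $\sum_B\varphi_B=1$. After rescaling, the arguments of $\varphi$ are flow coordinates for $r_B|_{\tilde z=0}$. So on this set $\varphi_B\circ\Phi_B$ is uniformly smooth and supported in $|\tilde X|<1$.

The sets $B^*=\Phi_B\{|\tilde X|\le5\}$ have bounded overlap. Indeed, on $B^*$ the functions $t,y_i,\eta_i$ vary by $O(\ell)$, $O(\ell\theta)$ and $O(\theta)$.

Call $b(z,X)$ *adapted* if it is supported in $\{|X|\le7,\ |z|\le\ell\theta,\ |r_0|\le c\theta^2\}$ and the functions $(b\varphi_B)(\ell\theta\tilde z,\Phi_B\tilde X)$ are bounded in $C^\infty$.

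**Lemma 4.5.** *Let $b$ be adapted, and suppose that every box with $b\varphi_B\ne0$ is admissible. Let $\omega(X)$ equal $1$ on the corresponding sets $B^*$, with $|\partial^\alpha\omega|\lesssim\theta^{-2|\alpha|}$. Then, for $s=q$ and any $\epsilon>0$,*
$$\|\mathrm{Op}(b)u\|_{L^s}\lesssim\mathbf C(h)\,h^{-\sigma(s)}\theta^{\kappa(s)-\epsilon}\Big(\ell^{-1/2}\|\mathrm{Op}(\omega)u\|_{L^2(z<2\ell\theta)}+\ell^{1/2}\|u\|_P\Big).$$
*If $b$ vanishes on $\{|z|\le c'\ell\theta,\ |r_0|\le c'\theta^2\}$ for a fixed $c'>0$, this holds for all $s\in[q_n,2^*]$ and without the factor $\mathbf C(h)$.*

*Proof.* All symbols lose at most $\theta^{-2}$ per derivative. Since $h\theta^{-4}\le h^{1-4\beta}$, the calculus applies.

*Decoupling.* Fix $z$, and localize $x'$ smoothly to a cube of side $\theta^2$ with center $x_*'$. The localized function $\mathrm{Op}(b\varphi_B)u$ has semiclassical frequencies in a set
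$$\{|r_0(x_*',\xi')|\lesssim\theta^2,\ |\eta-\eta_B|\lesssim\theta\}.$$
For a fixed cube, these sets have bounded overlap. Apply (BD), which (4.2) permits, and then Minkowski's inequality in the cubes and in $z$. This gives
$$\|\mathrm{Op}(b)u\|_{L^s}\lesssim\theta^{-\epsilon}\Big(\sum_B\|\mathrm{Op}(b\varphi_B)u\|_{L^s}^2\Big)^{1/2}.$$

*Rescaling.* In the $B$-th term, replace $u$ by $u_B=\mathrm{Op}(\chi_0\circ\Phi_B^{-1})u$ and make the substitution (4.3).

For the coordinate change and phase in (4.3), the transformation formula for a symbol $f$ involves only terms $h^j\partial_{\xi'}^\alpha f$ with $|\alpha|\le2j$. Such a term is again adapted, with a gain $(h\theta^{-4})^j$. So $\mathrm{Op}(b\varphi_B)$ becomes an $\tilde h$-pseudodifferential operator with uniformly smooth symbol, microsupported where the rescaled $b\varphi_B$ is supported. On $u_B$ and for $\tilde z<2$, the operator $\theta^{-2}P$ becomes the operator attached to $(r_B,\tilde h)$, up to $O(\tilde h)$.

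Apply the definition of $\mathbf C(h)$, using Lemma 4.1 and $\tilde h\ge h$. For the last assertion, apply Lemma 4.3 instead. Since
$$(\ell^n\theta^{n-1})^{1/s-1/2}\,\tilde h^{-\sigma(s)}=h^{-\sigma(s)}\theta^{\kappa(s)}\ell^{-1/2},$$
we get
$$\|\mathrm{Op}(b\varphi_B)u\|_{L^s}\lesssim\mathbf C(h)h^{-\sigma(s)}\theta^{\kappa(s)}\ell^{-1/2}\big(\|u_B\|+\ell h^{-1}\|Pu_B\|\big),$$
with the norms on the right taken over $z<2\ell\theta$.

*Summation.* In that region,
$$\ell\{r,\chi_0\circ\Phi_B^{-1}\}=\{r_B,\chi_0\}\circ\Phi_B^{-1}$$
is a bounded symbol supported in $B^*$. By bounded overlap and almost orthogonality,
$$\sum_B\big(\|u_B\|+\ell h^{-1}\|Pu_B\|\big)^2\lesssim\|\mathrm{Op}(\omega)u\|^2_{L^2(z<2\ell\theta)}+\ell^2\|u\|_P^2.\qquad∎$$

## 5. Nondegenerate glancing points

Let $r\in\mathcal R$, and let $X_0$ be a glancing point at time $t_0$, with $|X_0|\le6$ and $|a(X_0)|\ge a_*>0$. Constants in this section may depend on $a_*$. The sign of $a$ plays no role.

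### 5.1. Approximate invariants

**Lemma 5.1.** *For every $N$ there are $2d+1$ real functions $Y_1,\dots,Y_d,\Theta_1,\dots,\Theta_d,I$ near $(0,X_0)$, each of the form*
$$F=F_0(z,X)+z\zeta F_1(z,X)$$
*with uniformly smooth coefficients, such that:*

1. *$\partial_zF_0=0$ at $z=0$.*
2. *$H_{\mathsf p}F=e_2\mathsf p+e_0$, where $e_0,e_2$ are functions of $(z,X)$ and $e_0=O((|z|+|r_0|)^N)$.*
3. *$(Y,\Theta,I)=(y,\eta,r_0)$ on $\{z=0,\ t=t_0\}$. On the glancing set, $I=0$ and $VY=V\Theta=0$.*

*Proof.* Substituting $\zeta^2=\mathsf p-r$ gives $H_{\mathsf p}F=e_2\mathsf p+e_1\zeta+e_0$, with
$$e_2=2\partial_z(zF_1),\qquad e_1=2\partial_zF_0+zH_rF_1,\qquad e_0=H_rF_0-2r\,\partial_z(zF_1)-zF_1\partial_zr.$$
We always take $F_0=f(X)-\frac12\int_0^zz'H_rF_1\,dz'$. Then $e_1=0$ and (1) holds, and $e_0$ depends linearly on $(f,F_1)$.

Let $\mathcal I$ be the ideal generated by $z$ and $r_0$. For $g=g(X)$ and $0\le j<k$ we have, modulo $\mathcal I^{k+1}$,
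$$(f,F_1)=(0,\,gz^jr_0^{k-1-j}):\qquad e_0\equiv-2(j+1)\,gz^jr_0^{k-j}-(2j+3)\,a\,gz^{j+1}r_0^{k-1-j},$$
$$(f,F_1)=(gr_0^k,\,0):\qquad e_0\equiv r_0^kH_{r_0}g+k\,g\,(H_ar_0)\,zr_0^{k-1}.$$
Since $a\neq0$, corrections of the first type reduce any element of $\mathcal I^k$ to a multiple of $r_0^k$ modulo $\mathcal I^{k+1}$. After this reduction, the second type contributes
$$r_0^k\Big(H_{r_0}g-\frac{2k}{3a}(H_ar_0)\,g\Big).\tag{5.1}$$
So an error in $\mathcal I^k$ is improved to one in $\mathcal I^{k+1}$ by solving a transport equation, with $g=0$ at $t=t_0$.

For $Y$ and $\Theta$, start from $F_1=0$ and the first integrals $f$ of $V$ that equal $y$ and $\eta$ at $t=t_0$. For $I$, start from $f=gr_0$, where $g=1$ at $t=t_0$ and (5.1) vanishes with $k=1$. Then iterate. ∎

### 5.2. Tangential dispersion

Let $Q$ be a smooth cutoff to bounded $\zeta$, defined by odd or even reflection in $z$, and equal to $1$ on a sufficiently large interval. It commutes with $(hD_z)^2$, and $[Q,R]=O(h)$ because $R$ is Lipschitz in $z$. Hence $\|Qu\|_P\lesssim\|u\|_P$. By ellipticity, $(1-Q)u$ and its $hD_z$-derivative are $O(h\|u\|_P)$.

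Fix a small $\delta>0$. For $\theta\ge h^\beta$ put
$$T=\theta^\delta,\qquad W=\theta^{1/(2\beta)},\qquad S=(1+iTP/h)^{-1}.$$
Note that $h^{1/2}\le W\le\theta^2$ and $\|Sw\|_P\lesssim T^{-1}\|w\|$.

**Proposition 5.2.** *There is $\rho_0>0$ with the following property. Let $h^\beta\le\theta\le\rho_0$. Let $b$ be supported in $\{|X-X_0|\le\rho_0,\ |z|,|r_0|\le\theta^2\}$, with $|\partial^\alpha b|\lesssim\theta^{-2|\alpha|}$. Put $\mathcal T=\mathrm{Op}(b)QS$. Then the kernel $K$ of $\mathcal T\mathcal T^*$ satisfies*
$$|K(x,\bar x)|\lesssim h^{1-n}\,\theta^{1-3\delta}\,(W/\ell)^d,\qquad\ell=|t-\bar t|\ge\theta.$$

*Proof.* Choose an even $N$ with $T^{N/2}\le W$. Cut off the functions of Lemma 5.1 outside a fixed neighborhood of $(0,X_0)$, using a product cutoff. Quantize them as
$$\mathbf F=\mathrm{Op}(F_0)+\mathrm{Op}(F_1)\,zhD_z.$$
By Lemma 5.1(1), $\mathbf F$ preserves both boundary conditions.

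Let $\mathcal A$ be the algebra of finite sums $\sum\mathrm{Op}(c_j)(hD_z)^j$, with all derivatives of the $c_j$ bounded. Then $[\mathcal A,\mathcal A]\subset h\mathcal A$. Let $\|\cdot\|_k$ be the semiclassical Sobolev norm of order $k$ in $z$.

**Step 1: Packets.** We have $K(x,\bar x)=\langle S^*f_{\bar x},S^*f_x\rangle$, where $f_x=Q\,\mathrm{Op}(b)^*\delta_x$.

Cut frequency space smoothly into cells of side $W$ in $\xi'$ and $W/\theta$ in $\zeta$, labelled by their centers $\xi$. Then $f_x=\sum_\xi f_{x,\xi}$. Each term is the restriction to $w_n>0$ of a function $g\pm g\circ\iota$, where $\iota$ is the reflection in $w_n$ and
$$g(w)=h^{-n}W^n\theta^{-1}e^{i(w-x)\cdot\xi/h}\,\Psi\Big(\frac{W(w'-x')}h,\frac{W(w_n-z)}{h\theta}\Big).$$
The profiles $\Psi$ lie in a bounded set of Schwartz functions.

By a *packet* at $(x,\xi)$ we mean a function $g_1+g_2\circ\iota$ on the half-space, with $g_1,g_2$ of this form, that is microlocalized in $|X|<8$. Elements of $\mathcal A$ map packets to packets. Since $h/W\le W$ and $z\le\theta^2$, Taylor expansion shows that
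$$\frac{\mathbf F-F(x,\xi)}W\qquad\text{and}\qquad\frac{P-\mathsf p(x,\xi)}{W(1+|\zeta|/\theta)}\tag{5.2}$$
also map packets to packets. For the reflected term, use $0\le z,w_n\le z+w_n$. This shows that multiplication of that term by $z$ or $w_n$ gains a factor $W$.

Put $\mathfrak m^2=h^{1-n}W^{n-1}/\theta$. A packet $f$ satisfies $\|f\|_k\lesssim(W/h)^{1/2}\mathfrak m$, even with the weight $\langle W(w_1-t)/h\rangle$. The dual of Lemma 4.4, with $\Delta=h/W$, therefore gives
$$\|S^*f\|\lesssim T^{-1}\mathfrak m.\qquad\text{Also,}\qquad h\|f\|_k\lesssim W\mathfrak m.\tag{5.3}$$

The function $f_{x,\xi}$ satisfies the boundary condition, and $\|S^*P\|\le2h/T$. Writing $\mathsf pf=Pf-(P-\mathsf p)f$ and using (5.2) and (5.3), we obtain
$$\|S^*f_{x,\xi}\|\lesssim T^{-1}\mathfrak m\,\mu,\qquad\mu=\begin{cases}W/(W+|\mathsf p(x,\xi)|),&|\zeta|\le C\theta,\\ W/(\theta|\zeta|),&|\zeta|>C\theta.\end{cases}\tag{5.4}$$

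**Step 2: Propagation.** Let $f=f_{x,\xi}$, $u=S^*f$ and $\mathcal P=1-iTP/h$, so that $\mathcal Pu=f$. We claim that, for all $j,k$,
$$\|(\mathbf F-F(x,\xi))^ju\|_k\lesssim W^j\,T^{-1}\mathfrak m.\tag{5.5}$$

Put $X^c=(x',\xi')$ and $L_0=(\mathbf F-F(x,\xi))/W$. Let $L_1,L_2,\dots$ be the operators $T^{-1}\mathrm{Op}(\arctan(X_i-X^c_i))$ together with multiplication by $T^{-1}\arctan^2$ of the normal variable. All the $L_i$ preserve the boundary condition and map packets to packets.

Since $h\le W^2$, we have $[L_i,L_j]\in\mathcal A$ and $[L_i,\mathcal A]\subset\mathcal A$. For $i\ge1$ we also have $[\mathcal P,L_i]\in\mathcal A$. For $i=0$, Lemma 5.1(2) gives
$$[\mathcal P,L_0]=-\frac TW\big(\mathrm{Op}(e_2)P+\mathrm{Op}(e_0)+\mathrm{Op}(e_1)hD_z+hA\big),\qquad A\in\mathcal A.$$
Here $e_1$ comes from the cutoff and vanishes near $(0,X^c)$.

We have $TP/W=i(h/W)(\mathcal P-1)$. Moreover $|\partial^\alpha e_0(0,X^c)|\lesssim T^{N-|\alpha|}$ for $|\alpha|\le N$, because $|r_0(X^c)|\lesssim T$. By Taylor's formula, $\mathrm{Op}(e_0)$ and $\mathrm{Op}(e_1)$ equal, modulo $h\mathcal A$, the factor $T^{N/2}$ times a polynomial in $L_1,L_2,\dots$ with coefficients in $\mathcal A$. Since $T^{N/2}\le W$,
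$$[\mathcal P,L_0]=A\mathcal P+\sum_\alpha A_\alpha L_1^{\alpha_1}L_2^{\alpha_2}\cdots,\qquad A,A_\alpha\in\mathcal A.$$

Order the monomials $\mathbf M=L_0^jL_1^{\alpha_1}L_2^{\alpha_2}\cdots$ first by $j$ and then by $|\alpha|$. Commuting $\mathcal P$ to the right gives
$$\mathcal P\mathbf Mu=f'+\sum_iA_i\mathbf M_iu,$$
where $f'$ is a packet, $A_i\in\mathcal A$, and the $\mathbf M_i$ are finitely many lower monomials.

The function $\mathbf Mu$ lies in the domain of $P$. So we may apply $S^*$, and then the elliptic estimate $\|w\|_{k+2}\lesssim\|w\|+\|Pw\|_k$. This gives, for some $k'$,
$$\|\mathbf Mu\|_k\lesssim\|S^*f'\|+\frac hT\|f'\|_k+\sum_i\|\mathbf M_iu\|_{k'}.$$
By (5.3) and induction on $\mathbf M$, for all $k$ simultaneously, $\|\mathbf Mu\|_k\lesssim T^{-1}\mathfrak m$. This proves (5.5).

**Step 3: Almost orthogonality.** Let $\bar u=S^*f_{\bar x,\bar\xi}$, and write $F=F(x,\xi)$ and $\bar F=F(\bar x,\bar\xi)$. Moving $\mathbf F$ across the inner product creates no boundary terms, and $\mathbf F^*-\mathbf F\in h\mathcal A$.

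Expand $(F-\bar F)^j=((\mathbf F-\bar F)-(\mathbf F-F))^j$ and use (5.5). This gives
$$|\langle u,\bar u\rangle|\lesssim_jT^{-2}\mathfrak m^2\,(W/|F-\bar F|)^j.$$

Let $W_1=W^{1-\epsilon}\le\theta^2$, with $\epsilon$ small. There are at most $W^{-2n}$ pairs of cells. So the pairs for which some invariant differs by more than $W_1$ are negligible. Using (5.4) for the other pairs, we get
$$|K|\lesssim T^{-2}\mathfrak m^2\Big(\frac{\theta^2}{W^{2n}}\iint_{|F-\bar F|\lesssim W_1}\mu\bar\mu\,d\xi\,d\bar\xi+O(W^\infty)\Big).\tag{5.6}$$
The condition in the integral is imposed on all $2d+1$ invariants. We may replace $W$ by $W_1$ in $\mu$ and $\bar\mu$.

**Step 4: Counting.** Treat $m=z\zeta=O(\theta^2)$ as an independent variable. By Lemma 5.1(3), for small $\rho_0$ we can use $\omega=(\Theta,I)$ as coordinates in place of $\xi'$. Write
$$Y=\mathcal Y(x',z,m,\omega),\qquad r=\mathsf r(x',z,m,\omega).$$
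Since $\mathsf r=0$ when $z=m=I=0$, in the region of integration we have
$$I=O(\theta^2),\qquad\partial_\Theta\mathsf r=O(\theta^2),\qquad\partial_I\mathsf r=1+O(\rho_0).$$

Write $\{r_0=0\}$ as $\tau=-\psi(x',\eta)$. At the base point, Lemma 5.1(3) gives
$$\partial_y\mathcal Y=\mathrm{Id},\qquad\partial_\Theta\partial_y\mathcal Y=0,\qquad\partial_\Theta\partial_t\mathcal Y=-\partial_\eta^2\psi.$$
The last matrix is invertible by (4.2).

The conditions in (5.6) say that $|\omega-\bar\omega|\lesssim W_1$ and $|\mathcal D|\lesssim W_1$, where
$$\mathcal D(\omega,\zeta,\bar\zeta)=\mathcal Y(x',z,z\zeta,\omega)-\mathcal Y(\bar x',\bar z,\bar z\bar\zeta,\omega).$$
If they have a solution, then $|y-\bar y|\lesssim\ell$. In that case $\mathcal D/(t-\bar t)$ is bounded in $C^\infty$. Its $\Theta$-derivative is $-\partial^2_\eta\psi+O(\rho_0)$, and its derivatives involving $\zeta$ or $\bar\zeta$ are $O(\theta^2/\ell)=O(\theta)$.

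Hence $\mathcal D=0$ defines a function $\Theta_*(I,\zeta,\bar\zeta)$, and the conditions force $|\Theta-\Theta_*|\lesssim W_1/\ell$. Replacing $\omega$ and $\bar\omega$ by $(\Theta_*,I)$ changes $\mathsf p$ and $\bar{\mathsf p}$ by $O(W_1)$. So the integral in (5.6) is
$$\lesssim W_1^{d+1}(W_1/\ell)^d\,\mathcal J,\qquad\mathcal J=\iiint_{|I|\lesssim\theta^2}\mu\bar\mu\,dI\,d\zeta\,d\bar\zeta.$$
In $\mathcal J$ we have $\mathsf p=\zeta^2+\mathsf r_1$ and $\bar{\mathsf p}=\bar\zeta^2+\mathsf r_2$. The $\mathsf r_j$ are smooth functions of $(I,\zeta,\bar\zeta)$ with $\partial_I\mathsf r_j=1+O(\rho_0)$. Their derivatives involving $\zeta$ or $\bar\zeta$ are $O(\theta)$.

We claim that $\mathcal J\lesssim W_1^2\log^3(1/W)$. First consider $|\zeta|,|\bar\zeta|\le C\theta$. Let $I_1(\zeta,\bar\zeta)$ and $I_2(\zeta,\bar\zeta)$ be the zeros in $I$ of $\mathsf p$ and $\bar{\mathsf p}$. Integration in $I$ gives at most
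$$\frac{CW_1^2\log(1/W)}{W_1+|I_1-I_2|}.$$
The Hessian of $I_1-I_2$ is $\operatorname{diag}(-2,2)+O(\rho_0)$. Hence $\{|I_1-I_2|\le s\}$ has area $O(s\log(1/s))$, which gives the claim in this region.

On $|\zeta|>C\theta$ we have $\int\mu\,d\zeta\lesssim W_1\theta^{-1}\log(1/W)$. For $|\bar\zeta|\le C\theta$ we have $\int\bar\mu\,dI\lesssim W_1\log(1/W)$, and $\bar\zeta$ ranges over a set of length $O(\theta)$. If both $|\zeta|$ and $|\bar\zeta|$ exceed $C\theta$, use instead that $I$ ranges over a set of length $O(\theta^2)$. The claim follows in all cases.

Inserting it in (5.6) gives
$$|K|\lesssim T^{-2}W^{-C\epsilon}h^{1-n}\theta\,(W/\ell)^d.$$
Choose $\epsilon$ so that $W^{-C\epsilon}\le\theta^{-\delta}$. ∎

### 5.3. Summation over angles

**Proposition 5.3.** *Let $b_0(X)$ be a bump function supported in $|X-X_0|\le\rho_0$. There is $\epsilon_0>0$ such that*
$$\|\mathrm{Op}(b_0)u\|_{L^q(z<1)}\lesssim\big(1+h^{\epsilon_0}\mathbf C(h)\big)\,h^{-\sigma(q)}\|u\|_P.$$

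*Proof.* For dyadic $\theta$ put
$$b_\theta=b_0\,\chi(z/c_1\theta^2)\,\chi(r_0/c\theta^2),\qquad b'_\theta=b_\theta-b_{\theta/2}.$$
Both are adapted to the admissible boxes of angle $\theta$ and length $c_1\theta$. Let $\theta_*$ be the least dyadic number with $\theta_*\ge h^\beta$. By Lemma 4.3, it suffices to estimate $b_{\theta_*}$ and the $b'_\theta$ with $\theta_*<\theta\le\rho_0$.

For each such symbol $b$, define $\mathcal T$ as in Proposition 5.2. By (4.5),
$$\|\mathrm{Op}(b)u\|_{L^q}\lesssim\big(\|\mathcal T\|_{L^2\to L^q}+h^{1/2-\sigma(q)}\big)\|u\|_P.$$

We split $K$ by smooth cutoffs in $t-\bar t$. A piece supported in $|t-\bar t|\lesssim\ell$ has $L^{s'}\to L^s$ norm at most
$$C\sup_{|J|=\ell}\|\mathbf 1_J(t)\mathcal T\|^2_{L^2\to L^s}.\tag{5.7}$$
To see this, write the cutoff as a Fourier integral and sum over neighboring intervals $J$.

*The pieces $b'_\theta$.* Multiply $b'_\theta$ by a cutoff to a time interval $J$ of length $\theta$. The last part of Lemma 4.5, together with Lemma 4.4, gives
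$$\|\mathbf 1_J\mathcal T\|_{L^2\to L^s}\lesssim h^{-\sigma(s)}\theta^{\kappa(s)-2\delta},\qquad s=q_n,q.$$
So the part of $K$ with $|t-\bar t|\lesssim\theta$ has $L^{q'}\to L^q$ norm $O(h^{-2\sigma(q)}\theta^{2\kappa(q)-4\delta})$.

The part with $|t-\bar t|\approx\ell\ge\theta$ has $L^{q_n'}\to L^{q_n}$ norm $O(h^{-2\sigma(q_n)}\theta^{-4\delta}(\ell/\theta)^{2/q_n})$. Interpolating with Proposition 5.2 bounds its $L^{q'}\to L^q$ norm by
$$Ch^{-2\sigma(q)}\theta^{-4\delta}(\ell/\theta)^{2/q}\big(\theta(W/\ell)^d\big)^{\vartheta}\lesssim h^{-2\sigma(q)}\theta^{\vartheta-2/q+d\vartheta/(2\beta)-4\delta}.$$
Here we used $d\vartheta\le2/q$, which holds for $q\le2^*$.

There are $O(\log(1/\theta))$ dyadic values of $\ell$. By (4.1), there is $\epsilon_1>0$ such that, for all sufficiently small $\delta$,
$$\|\mathrm{Op}(b'_\theta)u\|_{L^q}\lesssim\theta^{\epsilon_1}h^{-\sigma(q)}\|u\|_P.\tag{5.8}$$
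This is summable in $\theta$.

*The piece $b_{\theta_*}$.* Let $\theta_1\approx h^{\delta_1}$ be dyadic, with $\delta_1$ small, and write
$$b_{\theta_*}=b_{\theta_1}-\sum_{\theta_*<\theta\le\theta_1}b'_\theta.$$
On an interval $J$ of length $\theta_1$, estimate $b_{\theta_1}$ by Lemmas 4.5 and 4.4, and the sum by (5.8). After decreasing $\epsilon_1$, this gives
$$\|\mathbf 1_J\mathcal T\|_{L^2\to L^q}\lesssim T^{-1}\theta_1^{\epsilon_1}\,\mathbf C(h)\,h^{-\sigma(q)},\qquad T=\theta_*^\delta.$$
By (5.7), this controls the part of $K$ with $|t-\bar t|\lesssim\theta_1$.

The remaining part is bounded on $L^2$. Since $W\approx h^{1/2}$, its kernel is $O(\theta_*^{-3\delta}\theta_1^{-d}h^{\beta-n/2})$. By interpolation, its $L^{q'}\to L^q$ norm is at most
$$C\theta_*^{-3\delta}\theta_1^{-d}\,h^{(\beta+n/2)(1-2/q)-1}\,h^{-2\sigma(q)}.$$
The middle power of $h$ is positive by (4.1). Choose $\delta_1$ small and then $\delta\ll\epsilon_1\delta_1$. These choices depend only on $n,q,\beta$, so they can be made before $\rho_0$ is fixed. ∎

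## 6. Degenerate glancing points

*Proof of Proposition 4.2.* Suppose that $\mathbf C(h)$ is unbounded. Then there are $r_j\in\mathcal R$, $h_j\to0$ and $u_j$ such that $\mathbf C_j=\mathbf C(h_j)\to\infty$ and
$$\|u_j\|_P=1,\qquad\|\mathrm{Op}(\chi_0)u_j\|_{L^q(z<1)}\ge\tfrac12\mathbf C_jh_j^{-\sigma(q)}.\tag{6.1}$$
By Lemma 4.1, we may assume that $r_j\to r$ in $C^\infty(\Omega_9)$. For $b\in C_c^\infty(\Omega_6)$ define
$$\mathcal N(b)=\limsup_j\ \mathbf C_j^{-1}h_j^{\sigma(q)}\|\mathrm{Op}(b)u_j\|_{L^q(z<1)}.$$
Call a point *negligible* if $\mathcal N(b)=0$ for all $b$ supported in some neighborhood of it. It suffices to check this for one cutoff equal to $1$ near the point. By a partition of unity, $\mathcal N(b)=0$ whenever $\operatorname{supp}b$ consists of negligible points. We show that every point is negligible, which contradicts (6.1).

For the limit symbol $r$, let
$$\Sigma_k=\{z=r_0=a_0=\dots=a_{k-1}=0\}.$$
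By Lemma 4.3 and Proposition 5.3, all points outside $\Sigma_1$ are negligible.

Suppose that all points outside $\Sigma_k$ are negligible, where $1\le k\le N_0$. Let $Z\in\Sigma_k$. If $k<N_0$, assume in addition that $a_k(Z)\neq0$. It suffices to show that $Z$ is negligible. Let $b_0$ be a cutoff to a small neighborhood of $Z$.

Take $\ell$ small and $\theta=\ell^{k+1/2}$. Form the partition of Section 4.3 for $r$, and put
$$b=b_0\,\chi(z/\ell\theta)\,\chi(2r_0/c\theta^2)\sum_{B:\ \operatorname{supp}\varphi_B\cap\Sigma_k\ne\emptyset}\varphi_B.$$
Then $b=b_0$ near $\Sigma_k$, so $\mathcal N(b_0)=\mathcal N(b)$.

For fixed $\ell$ and large $j$, the symbol $b$ is also adapted to the boxes of $r_j$, with bounds independent of $\ell$. The center of each box that it meets lies within $O(\ell)$ in time, and $O(\theta)$ transversally, of $\Sigma_k$. At such a center,
$$|a_i|\lesssim\ell^{k-i}+\theta\qquad(i<k).$$
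Hence $\ell^{i+1}|a_i|\lesssim\ell^{k+1}+\ell\theta\ll\theta$ for all $i<N_0$. Also $\ell^{N_0+1}\le\theta$. So these boxes are admissible, and Lemma 4.5 gives
$$\mathcal N(b_0)\lesssim\theta^{\kappa(q)-\epsilon}\Big(1+\ell^{-1/2}\limsup_j\|\mathrm{Op}(\omega)u_j\|_{L^2(z<2\ell\theta)}\Big),\tag{6.2}$$
with a constant independent of $\ell$.

If $k=N_0$, take $\omega=1$. Since $N_0\kappa(q)\ge1$, the right side of (6.2) tends to $0$ with $\ell$, provided $\epsilon$ is small.

If $k<N_0$, take $\omega=\omega_0(X)\chi(a_{k-1}/C\ell)$, where $\omega_0$ is a fixed cutoff near $Z$. Let $\psi(z)$ be a fixed cutoff near $z=0$. On the support of $\psi\omega_0$, the function $H_{r_j}a_{k-1}$ is close to $\partial_\tau r(Z)\,a_k(Z)\ne0$. Let $G$ be a bounded primitive of $\chi^2$, and put
$$\mathbf B=\psi(z)^2\,\mathrm{Op}\big(\omega_0^2\,G(a_{k-1}/C\ell)\big).$$
This operator preserves the boundary condition, and its norm is $O(1)$ as $j\to\infty$, uniformly in $\ell$. Hence $\langle\frac ih[P,\mathbf B]u_j,u_j\rangle=O(1)$.

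The principal symbol of $\frac ih[P,\mathbf B]$ is
$$(C\ell)^{-1}\psi^2\omega^2H_{r_j}a_{k-1}+O(1)+O(1)\,\zeta.$$
By Gårding's inequality, $\limsup_j\|\psi\,\mathrm{Op}(\omega)u_j\|^2\lesssim\ell$. So again the right side of (6.2) tends to $0$ with $\ell$.

In both cases $\mathcal N(b_0)=0$. By induction on $k$, every point is negligible. ∎

## 7. Applications

*Proof of Theorem 2.3.* Let $q_0<q\le2^*$, $h=1/\lambda$ and $u=\Pi_\lambda u$. Then
$$\|u\|_{H^2_h}+h^{-1}\|(h^2\Delta_g+1)u\|\lesssim\|u\|.$$
This bound is preserved by interior cutoffs and by product cutoffs. It is also unaffected by the lower order terms of $h^2\Delta_g$ in boundary normal coordinates.

In the interior, (KTZ) gives the desired estimate. Near the boundary, the part of $u$ with large tangential frequency is $O(h\|u\|)$ in $H^1_h$ by ellipticity, and Sobolev embedding applies.

Near a point that is not glancing, use the proof of Lemma 4.3. That proof needs only the curvature of the fibers of $\{\mathsf p=0\}$, so it applies to the Laplacian itself.

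Near a glancing point, choose one fixed admissible box centered there. Make the substitution (4.3) and apply Proposition 4.2.

A finite partition of unity gives the theorem for $q_0<q\le2^*$. For $q>2^*$, interpolate with the case $q=\infty$, which is contained in [SS2]. ∎

*Proof of Theorem 2.4.* By Theorem 2.3, the hypothesis of Theorem 2.1 holds with $\gamma=\sigma$ at $p'$ and at $q$. Moreover,
$$\sigma(p')+\sigma(q)-1=n\big(\tfrac1p-\tfrac1q\big)-2.$$
Since $q_0<2^*$, we may take $p'=q=2^*$, which gives (1.1). ∎
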